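\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Forms bounded away from zero]{Decomposable forms bounded away from zero at integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the real forms in $n=2s+t$ variables which split into $t$ real and $s$ pairs of conjugate linear forms, all linearly independent. For $s+t\ge3$ we prove that, up to proportionality, those bounded away from zero on $\Z^n\setminus\{0\}$ form a set of Hausdorff dimension $s(s+1)$ if $t=0$, $2s+2$ if $t=2$, and $2s$ otherwise. This extends to every signature the theorem of Einsiedler, Katok and Lindenstrauss on the conjecture of Cassels and Swinnerton-Dyer. We also prove Littlewood's conjecture for pairs of vectors in $\R^k$ outside a set of dimension zero.
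\end{abstract}

\maketitle

\section{Introduction}

This paper determines, for every signature, the size of the set of decomposable forms which stay away from zero at the non-zero integer points. In dynamical terms, we compute the dimension of the set of bounded orbits of an arbitrary maximal torus of $\mathrm{SL}_n(\R)$ in the space of lattices.

We first fix the notation. A \emph{form of signature} $(s,t)$ is a real polynomial in $n=2s+t$ variables which is a product of $n$ linearly independent linear forms, of which $t$ are real and the others make up $s$ conjugate pairs. The proportionality classes of such forms make up a manifold $\mathcal F_{s,t}$ of dimension $n(n-1)$. A form $f$ is \emph{admissible} if
$$\inf\{|f(v)|: v\in\Z^n\setminus\{0\}\}>0.$$
The basic examples are the norm forms of number fields. Put $G=\mathrm{SL}_n(\R)$ and $\Gamma=\mathrm{SL}_n(\Z)$, and identify $X=G/\Gamma$ with the space of unimodular lattices in $\R^n$.

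The central problem in the subject goes back to Cassels and Swinnerton-Dyer \cite{CS}; see also \cite{Ma}. It implies Littlewood's conjecture.

\medskip
\textbf{Conjecture 1.} \emph{For $n\ge3$, every admissible form of signature $(0,n)$ is proportional to a form with rational coefficients.}
\medskip

Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that the exceptions have Hausdorff dimension zero. Tomanov \cite{T2} took up the other signatures. He showed that the forms with discrete values at the integer points and without non-trivial rational zeros are the norm forms and the quasi-norm forms. He also showed that the analogue of Conjecture 1 fails whenever $s>0$ and $n\ge3$. His counterexamples come from a norm form by replacing its $s$ definite quadratic factors by other definite quadratic forms in the same pairs of linear forms. It is natural to ask whether this is the only source of failure, and how many admissible forms there are.

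The replacement just described multiplies $f$ by a function bounded away from $0$ and $\infty$. The forms obtained in this way are exactly those with the same \emph{zero locus} $\{v\in\R^n:f(v)=0\}$. So admissibility depends only on the zero locus. The zero loci make up a manifold $\mathcal Z_{s,t}$, and $\mathcal F_{s,t}\to\mathcal Z_{s,t}$ is a smooth fibre bundle with fibres of dimension $2s$. Put
$$
\kappa(s,t)=\begin{cases}s(s-1)&\text{if } t=0,\\ 2&\text{if } t=2,\\ 0&\text{otherwise.}\end{cases}
$$
Our main result is the following.

\begin{thm}\label{main}
Let $s+t\ge3$. The zero loci of the admissible forms of signature $(s,t)$ form a subset of $\mathcal Z_{s,t}$ of Hausdorff and packing dimension $\kappa(s,t)$. Hence the admissible forms have Hausdorff and packing dimension $2s+\kappa(s,t)$ in $\mathcal F_{s,t}$.
\end{thm}

The condition $s+t\ge3$ is necessary. For $s+t=2$ the admissible forms have full dimension by \cite{KM}, and for $s+t=1$ every form is admissible.

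Tomanov's examples have dimension $2s$. So they have the largest possible dimension precisely when $t\notin\{0,2\}$. In the two remaining cases there are larger families. Let $F$ be a totally real number field with integral basis $(\omega_k)$, and let $\lambda_i(y)=\sum_k\sigma_i(\omega_k)y_k$, where $\sigma_i$ runs over the embeddings of $F$. If $[F:\Q]=s$, the form
\begin{equation}\label{fam0}
\prod_{i=1}^s\Big(\lambda_i(y)^2+\big(\lambda_i(z)+\sum_{j\ne i}m_{ij}\lambda_j(y)\big)^2\Big)
\end{equation}
is admissible for all real $m_{ij}$. For $m_{ij}=0$ it is a quasi-norm form. If $[F:\Q]=s+1$, the form
\begin{equation}\label{fam2}
\big(\lambda_0(z)-\xi\lambda_0(y)\big)\big(\lambda_0(z)-\eta\lambda_0(y)\big)\prod_{i=1}^s\big(\lambda_i(y)^2+\lambda_i(z)^2\big)
\end{equation}
is admissible for a set of $(\xi,\eta)$ of dimension $2$. The substance of Theorem \ref{main} is the upper bound.

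Every maximal torus of $G$ is the Zariski identity component of the stabilizer of a form \cite[\S2.2]{T2}, so the theorem can be restated as follows.

\begin{cor}\label{cor}
Let $H\subset G$ be a maximal torus of signature $(s,t)$ and real rank $s+t-1\ge2$. The set of $x\in X$ with bounded orbit $Hx$ has Hausdorff and packing dimension $4s+t-1+\kappa(s,t)$.
\end{cor}

The method also gives a Littlewood-type theorem for vectors. Write $\langle\xi\rangle$ for the distance from $\xi\in\R^k$ to $\Z^k$.

\begin{thm}\label{little}
Let $k,l\ge1$ satisfy $\gcd(k+1,l)=\gcd(k,l+1)=1$; for instance, let $k=l$. Then
$$\liminf_{q\to\infty}\,q\,\langle q\xi\rangle^k\langle q\eta\rangle^l=0$$
for all $(\xi,\eta)\in\R^k\times\R^l$ outside a set of Hausdorff and packing dimension zero.
\end{thm}

The case $k=l=1$ is proved in \cite{EKL}. For larger $k,l$ the conclusion is stronger than the multiplicative Littlewood property of the $k+l$ coordinates.

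Both theorems follow from an entropy bound. Let $\R^n=V_1\oplus\dots\oplus V_r$ be a decomposition into coordinate blocks of dimensions $n_i$, with projections $\pi_i$. Let $A\subset G$ be the group of matrices acting on each $V_i$ by a positive scalar. Put $a_i=\exp(\pi_i-\frac{n_i}{n}I)\in A$. Call a pair $i\ne j$ \emph{exceptional} if $n$ and the numbers $n_k$, $k\ne i,j$, have a common divisor greater than $1$.

\begin{thm}\label{entropy}
Let $r\ge3$, and let $\mu$ be an $A$-invariant ergodic probability measure on $X$ with compact support.
\begin{enumerate}
\item[(a)] If some block has dimension $1$, then for every $i$ we have $h_\mu(a_i)\le\sum_j n_in_j$, where $j$ runs over the indices which form an exceptional pair with $i$.
\item[(b)] If all blocks have dimension $2$, then $h_\mu(a_i)\le r-1$ for every $i$.
\end{enumerate}
\end{thm}

The classification theorems of \cite{EKL,EL2} need a maximal split torus, and $A$ is not one as soon as some $n_i>1$. Such groups behave differently: Wang and Wei \cite{WW} construct bounded orbits with non-homogeneous closures for diagonal subgroups of every rank from $2$ to $n-2$. The work closest to ours is that of Einsiedler and Lindenstrauss \cite{EL3}, which treats non-maximal tori in forms of $\mathrm{SL}_2^k$. We take our general scheme from it: pass to a factor over which a singular element has zero entropy, deduce very fast recurrence along a unipotent group, and confront this with arithmetic. The use of ergodic components of singular elements is due to Katok and Spatzier \cite{KS}, and the passage from entropy to dimension follows \cite{EKL}.

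What is new here is the arithmetic step for $\mathrm{SL}_n$. A gap between successive minima turns the recurrences into a rational matrix algebra which is almost normalized by $A$. Its root spaces bound the entropy, and Wedderburn's theory then restricts it. Conjecture 1 itself is not settled by this argument. In particular, we do not know whether the admissible zero loci are countable when $t\notin\{0,2\}$.

Section 2 collects the facts on lattices, entropy and Lie algebras that we need. Theorem \ref{entropy} is proved in Section 3. Theorems \ref{main} and \ref{little} are deduced from it in Sections 4 and 5.

\section{Preliminaries}

\subsection{Lattices and forms}\label{forms}
All norms are Euclidean; on $M_n(\R)$ we use the Hilbert--Schmidt norm. For $x\in X$ put $\End(x)=\{\theta\in M_n(\R):\theta x\subset x\}$. A subspace of $\R^n$ or of $M_n(\R)$ is \emph{$x$-rational} if it is spanned by elements of $x$ or of $\End(x)$. When $x$ stays in a compact set, the non-zero vectors of all exterior powers of $x$ and of $\End(x)$ have norms bounded away from $0$.

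\begin{lem}\label{slope}
Suppose that $Ax$ is bounded, $W\subset\R^n$ is $x$-rational and $\pi_kW\subset W$. Then $\dim\pi_kW=\frac{n_k}{n}\dim W$.
\end{lem}

\begin{proof}
The element $a_k^\tau$ multiplies the wedge of a basis of $W\cap x$ by $e^{\lambda\tau}$, where $\lambda=\dim\pi_kW-\frac{n_k}{n}\dim W$. This wedge cannot tend to $0$ as $\tau\to\pm\infty$, so $\lambda=0$.
\end{proof}

For forms of signature $(s,t)$ we take $r=s+t$, with $s$ blocks of dimension $2$ and $t$ of dimension $1$. Every such form is proportional to $f_0\circ g$ with $g\in G$, where $|f_0(v)|=\prod_i\|\pi_iv\|^{n_i}$. Since $\inf_{a\in A}\|av\|$ is comparable to $|f_0(v)|^{1/n}$, Mahler's criterion shows that $f_0\circ g$ is admissible if and only if $Ag\Z^n$ is bounded. The zero locus of $f_0\circ g$ determines, and is determined by, the unordered decomposition $\R^n=\bigoplus g^{-1}V_i$. So $\mathcal Z_{s,t}$ is finitely covered by $C\backslash G$, where $C$ is the block diagonal subgroup of $G$. Note that $\dim C=4s+t-1$.

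\subsection{Leafwise measures}
For $i\ne j$ put $\fu_{ij}=\pi_iM_n(\R)\pi_j=\Hom(V_j,V_i)$. Write $u_p=I+p$ and $U_{ij}=\{u_p:p\in\fu_{ij}\}$. The element $a\in A$ acts on $\fu_{ij}$ by a scalar $e^{\alpha_{ij}(a)}$. Two distinct roots $\alpha_{ij}$ are proportional only if they are opposite, so the $U_{ij}$ are the coarse Lyapunov subgroups of $A$.

Let $\mu$ be as in Theorem \ref{entropy}, and let $\mu_x^{ij}$ be its leafwise measures along $U_{ij}$, viewed as measures on $\fu_{ij}$. The linear span of the support of $\mu_x^{ij}$ is an $A$-invariant function of $x$. Hence it is almost everywhere equal to a fixed subspace $P_{ij}$. We use the following results; see \cite{EK} and \cite[\S\S6--9]{EL1}.

\begin{enumerate}
\item[(L1)] There are constants $0\le d_{ij}\le\dim P_{ij}$ such that, for almost every $x$,
$$\lim_{\rho\to0}\frac{\log\mu_x^{ij}(\{\|p\|\le\rho\})}{\log\rho}=d_{ij}.$$
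\item[(L2)] $h_\mu(a)=\sum_{i\ne j}\max(\alpha_{ij}(a),0)\,d_{ij}$ for $a\in A$. In particular,
$$\sum_{j\ne i}d_{ij}=h_\mu(a_i)=h_\mu(a_i^{-1})=\sum_{j\ne i}d_{ji}.$$
\item[(L3)] (The high entropy theorem.) If $k,i,j$ are distinct and $P_{ki}P_{ij}\ne0$, then $\mu$ is invariant under a non-trivial one-parameter subgroup of $U_{kj}$.
\item[(L4)] (See also \cite[\S9]{MT}.) Let $c\in A$, and let $\nu$ be a $c$-invariant ergodic probability measure with compact support. There is a measurable partition $\eta$, with atoms contained in orbits of the unstable horospherical group of $c$, such that $c^{-1}\eta$ refines $\eta$ and $h_\nu(c)=H_\nu(c^{-1}\eta\mid\eta)$.
\end{enumerate}

\subsection{Topological entropy}
Put $B_\rho=\{b\in G:\|b-I\|\le\rho\}$. Let $Y\subset X$ be compact and let $c\in A$. If $\rho$ is small, then $b\mapsto bx$ is injective on $B_\rho\cup cB_\rho c^{-1}\cup c^{-1}B_\rho c$ for every $x\in Y$. Induction on $|k|$ then gives:

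\begin{enumerate}
\item[(T1)] Let $J\ni0$ be an interval of integers and let $b\in B_\rho$. If $c^kx\in Y$ and $c^kbx\in B_\rho c^kx$ for all $k\in J$, then $c^kbc^{-k}\in B_\rho$ for all $k\in J$.
\end{enumerate}
We also need the following form of the variational principle.
\begin{enumerate}
\item[(T2)] Let $A^+\subset A$ be the exponential of a closed convex cone with non-empty interior, and suppose that $A^+Y\subset Y$. For $c\in A^+$, the entropy $h_{\rm top}(c|Y)$ is the supremum of $h_\mu(c)$ over the $A$-invariant ergodic probability measures $\mu$ on $Y$.
\end{enumerate}
To see this, average a $c$-invariant measure on $Y$ over F\o lner sets contained in $A^+$, which does not change its entropy. Pass to a limit, using the upper semicontinuity of entropy \cite[\S9]{EKL}, and take ergodic components.

\subsection{Lie algebras containing a nilpotent element of rank one}
We use a classical theorem \cite[Theorem 1.4]{Ka}: an irreducible semisimple subalgebra of $\mathfrak{gl}_m(\C)$ which is normalized by a transvection is $\mathfrak{sl}_m$ or a symplectic algebra.

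\begin{prop}\label{rankone}
Let $\fn\subset\mathfrak{gl}_n(\Q)$ be a Lie algebra acting irreducibly on $\Q^n$. Suppose that $\fn_\C$ contains a nilpotent matrix of rank one. Then $[\fn,\fn]$ is simple over $\Q$ and contains a non-zero nilpotent matrix.
\end{prop}

\begin{proof}
The $\fn_\C$-module $\C^n$ is semisimple, and its isotypic components are Galois conjugate. The rank one matrix $z$ acts non-trivially on exactly one irreducible summand, so all multiplicities are $1$. Thus the commutant of $\fn$ is a number field $F$, $\Q^n=F^m$, and $\C^n=\bigoplus_\sigma W_\sigma$, where $\sigma$ runs over the embeddings of $F$ and each $W_\sigma$ is irreducible.

Let $\fs_\sigma$ be the image of $[\fn,\fn]_\C$ in $\mathfrak{gl}(W_\sigma)$. If $z$ acts non-trivially on $W_\sigma$, then $\fs_\sigma$ contains $z$, and so it is special linear or symplectic. The ideal generated by $z$ maps onto $\fs_\sigma$ and acts trivially on the other summands. Galois conjugation now gives $[\fn,\fn]_\C=\bigoplus_\sigma\fs_\sigma$. Hence $[\fn,\fn]$ is an $F$-subalgebra of $\mathfrak{gl}_m(F)$. It is $\mathfrak{sl}_m(F)$ or the algebra of an alternating form on $F^m$, and both have the stated properties.
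\end{proof}

\section{Proof of Theorem \ref{entropy}}

In this section $r\ge3$, $\mu$ is as in Theorem \ref{entropy}, and $Y$ is its support.

\subsection{Measures with unipotent invariance}

\begin{prop}\label{unip}
Suppose that $\mu$ is invariant under a non-trivial one-parameter subgroup $U$ of some $U_{ij}$. Then no block has dimension $1$. If all blocks have dimension $2$, then $h_\mu(a_i)\le r-1$ for every $i$.
\end{prop}

\begin{proof}
Let $x\in Y$. By Ratner's theorem \cite{Ra} and its arithmetic form (\cite[Proposition 3.2]{Sh}, \cite[Theorem 1]{T1}), the compact set $\overline{Ux}$ is an orbit $L_xx$. Here $L_x$ is the identity component of a real algebraic group whose radical is unipotent and whose Lie algebra $\fl_x$ is $x$-rational. Since $A$ normalizes $U$, we have $\fl_{ax}=\Ad(a)\fl_x$. Every orbit of $\Ad(a_i)$ in a Grassmannian converges to a fixed point. By Poincar\'e recurrence and ergodicity, $\fl_x$ is therefore almost everywhere equal to one algebra $\fl\ne0$ normalized by $A$.

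Let $\fn$ be the normalizer of $\fl$ in $\mathfrak{gl}_n(\R)$; it contains every $\pi_i$. Let $S\supset A$ be the identity component of the normalizer of $\fl$ in $G$. The lattices $x$ for which $\fl$ is $x$-rational form countably many $S$-orbits. By ergodicity, $\mu$ is carried by one orbit $Sx_0$, and we may assume that $x_0\in Y$ and $\fl_{x_0}=\fl$. Thus $\mu_x^{ij}$ is carried by countably many cosets of $\fn\cap\fu_{ij}$, and
\begin{equation}\label{dn}
d_{ij}\le\dim(\fn\cap\fu_{ij}).
\end{equation}

\emph{Case 1: $\fn$ preserves an $x_0$-rational subspace $W\ne0,\R^n$.} By Lemma \ref{slope}, $0<\dim\pi_iW<n_i$ for all $i$. So no block has dimension $1$.

Suppose that all $n_i=2$. Then $W$ meets every block in a line, and $A$ acts on $W$ and on $\R^n/W$ as the full positive diagonal group of $\mathrm{SL}_r(\R)$. The space $W$ is $x$-rational for all $x\in Sx_0$, and the covolume of $W\cap x$ is $A$-invariant. Hence $\mu$ is carried by the compact invariant set $Y'$ of those $x\in Y$ for which $W\cap x$ is a lattice in $W$ of a certain fixed covolume.

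The map $x\mapsto(W\cap x,\ x\bmod W)$ sends $Y'$ equivariantly into a product of two compact invariant sets of lattices of rank $r\ge3$. On these sets $a_i$ has zero topological entropy, by \cite{EKL} (or by (T2) and part (a) of Theorem \ref{entropy}, whose proof does not use part (b)). Each fibre lies in a compact orbit of the vector group $\Hom(\R^n/W,W)$. On this group $a_i$ has the eigenvalue $e$ with multiplicity $r-1$, and its other eigenvalues are $1$ and $e^{-1}$. So the fibres have entropy at most $r-1$. Bowen's inequality \cite[Theorem 17]{Bo} gives $h_\mu(a_i)\le r-1$.

\emph{Case 2: there is no such $W$.} The common kernel of the radical of $\fl$ is non-zero, $x_0$-rational and $\fn$-invariant. So it is $\R^n$, and $\fl$ is semisimple. Since $L_{x_0}x_0$ is compact, $\fl$ contains no non-zero $x_0$-rational nilpotent matrix (Godement's criterion). As $\fl$ is a non-zero rational ideal of $[\fn,\fn]$, Proposition \ref{rankone} shows that $\fn_\C$ contains no nilpotent matrix of rank one.

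Suppose that $n_1=1$. Then $\fn\cap\fu_{j1}=0$ for all $j\ne1$, so $\fn$ preserves the line $V_1$, and the semisimple algebra $\fl$ annihilates it. The common kernel of $\fl$ is then non-zero, $x_0$-rational and $\fn$-invariant. This forces $\fl=0$, a contradiction.

Suppose that all $n_i=2$. Every two-dimensional space of complex $2\times2$ matrices contains a matrix of rank one. Hence $\dim(\fn\cap\fu_{ij})\le1$, and we conclude by \eqref{dn} and (L2).
\end{proof}

\emph{In the rest of this section we assume that $\mu$ is not invariant under any non-trivial one-parameter subgroup of any $U_{ij}$.} We study one pair of indices, which we number $(1,2)$, and write $a=a_1$, $P=P_{12}$ and $d=d_{12}$.

\subsection{Recurrence along $U_{12}$}
Fix $c\in A$ whose eigenspaces are $V_1\oplus V_2,V_3,\dots,V_r$, and whose distinct eigenvalues differ by factors of at least $e$.

\begin{lem}\label{factor}
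There is an $A$-equivariant Borel map $\Phi$, defined on a conull set, which is constant along $U_{12}$-orbits in that set and generates a $\sigma$-algebra $\mathcal G$ with $h_\mu(c\mid\mathcal G)=0$.
\end{lem}

\begin{proof}
Let $\beta_1,\dots,\beta_m$ be the roots which are positive on $c$. They are pairwise non-proportional and different from $\pm\alpha_{12}$. Choose $v\in A$ with $\alpha_{12}(v)\ne0$ such that the ratios $\tau_k=\beta_k(v)/\beta_k(c)$ are distinct, and number the roots so that $\tau_1>\dots>\tau_m$. The element $b_k=vc^{-\tau_k}$ satisfies
$$\beta_k(b_k)=0,\qquad \beta_l(b_k)<0\ \ (l>k),\qquad \alpha_{12}(b_k)\ne0.$$

For almost every $x$, the forward and backward empirical measures of $x$ under $b_k$ converge to the same probability measure $\Phi_k(x)$. The set of such $x$ is $A$-invariant, $\Phi_k$ is $A$-equivariant, and $\mu=\int\Phi_k\,d\mu$. Let $u$ commute with $b_k$, and let $u'$ be contracted by $b_k$ or by $b_k^{-1}$. Whenever both sides are defined,
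\begin{equation}\label{hopf}
\Phi_k(u'ux)=u_*\Phi_k(x).
\end{equation}
In particular, $\Phi=(\Phi_1,\dots,\Phi_m)$ is constant along $U_{12}$-orbits.

Let $I_x$ be the closed subgroup of those $p\in\fu_{\beta_k}$ for which $u_p$ preserves $\Phi_k(x)$. Then $I_{gx}=e^{\beta_k(g)}I_x$ for $g\in A$. As $\lambda\to0$, the group $\lambda I_x$ converges to the linear span of $I_x$. By Poincar\'e recurrence, $I_x$ is almost surely a linear subspace, and by ergodicity it is constant. It then preserves $\mu$, so it is trivial.

Let $U^{(k)}$ be generated by the groups $U_{\beta_l}$, $l\ge k$. Then $U^{(k)}=U^{(k+1)}U_{\beta_k}$, and $U^{(1)}$ is the unstable horospherical group of $c$. Suppose that $\Phi(gx)=\Phi(x)$ with $g\in U^{(k)}$, and that all the groups $I_x$ are trivial. By \eqref{hopf}, $g\in U^{(k+1)}$. By induction, $\Phi$ is injective on the intersection of each $U^{(1)}$-orbit with a conull set.

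Let $\nu$ be a typical $c$-ergodic component of $\mu$, and let $\eta$ be as in (L4). We have shown that $\eta$ and $\mathcal G$ together separate points modulo $\nu$. So for $\varepsilon>0$ there is a finite $\mathcal G$-measurable partition $\mathcal Q$ with $H_\nu(c^{-1}\eta\mid\eta\vee\mathcal Q)<\varepsilon$. By the chain rule,
$$k\,h_\nu(c)=H_\nu(c^{-k}\eta\mid\eta)\le H_\nu\Big(\bigvee_{j=0}^{k-1}c^{-j}\mathcal Q\Big)+k\varepsilon.$$
Thus the factor $\mathcal G$ carries all the entropy of $\nu$. Integrating, the same holds for $\mu$. The entropy is finite, so the Abramov--Rokhlin formula gives $h_\mu(c\mid\mathcal G)=0$.
\end{proof}

\begin{prop}\label{rec}
Let $\varepsilon>0$ and let $D$ be a positive integer. For every sufficiently large integer $T$, the following holds for a set of $x$ of measure at least $0.9$. The unit ball of $P$ has an $e^{-T}$-separated subset $\Sigma$ with $|\Sigma|\ge e^{(d-2\varepsilon)T}$ such that, for every $p\in\Sigma$, the ring $\End(x)$ contains a matrix
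\begin{equation}\label{gamma}
\gamma=u_p^{-1}a^{-T}ba^T,\qquad \|b-I\|\le\tfrac12,\qquad \|[b,\pi_k]\|\le e^{-DT}\ \ (k\ge3).
\end{equation}
\end{prop}

\begin{proof}
Cut $Y$ into finitely many small Borel pieces, and cut each piece into local $U_{12}$-orbits. This gives a measurable partition $\zeta$ with $\zeta(x)\subset\{u_px:\|p\|\le1\}$, whose conditional measures $\mu_x^\zeta$ are normalized restrictions of the leafwise measures. By Lemma \ref{factor}, $\zeta$ refines $\mathcal G$ modulo null sets. By (L1), the measure of
$$G_T=\big\{y:\ \mu_y^\zeta(\{u_py:\|p\|\le e^{-T}\})\le e^{-(d-\varepsilon)T}\big\}$$
tends to $1$.

Take $\rho\le\frac12$ for which (T1) holds for $c$. Let $\mathcal P$ be a finite partition of $Y$ in which any two points of one atom differ by an element of $B_\rho$. Put
$$\mathcal Q_T=\{G_T,Y\setminus G_T\}\vee a^{-T}\bigvee_{|k|\le DT}c^{-k}\mathcal P.$$
Since $a$ preserves $\mu$ and $\mathcal G$, Lemma \ref{factor} gives
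$$H_\mu(\mathcal Q_T\mid\zeta)\le\log2+H_\mu\Big(\bigvee_{|k|\le DT}c^{-k}\mathcal P\ \Big|\ \mathcal G\Big)=o(T).$$
By Markov's inequality, with probability tending to $1$ we have $x\in G_T$ and $\mu_x^\zeta(\mathcal Q_T(x))\ge e^{-\varepsilon T}$.

For a typical such $x$, consider the $p\in P$ for which $u_px$ is a typical point of $\zeta(x)\cap\mathcal Q_T(x)$. Let $\Sigma$ be a maximal $e^{-T}$-separated set of them. Since $\mathcal Q_T(x)\subset G_T$, we get $|\Sigma|\ge e^{(d-2\varepsilon)T}$. For $p\in\Sigma$, (T1) gives $a^Tu_px=ba^Tx$ with $c^kbc^{-k}\in B_\rho$ for $|k|\le DT$. This implies the bounds on $b$, and $\gamma x=x$.
\end{proof}

\subsection{An almost normalized algebra}
Let $\partial$ denote $\ad\pi_1$, extended as a derivation to the exterior algebra of $M_n(\R)$. It is self-adjoint with integer eigenvalues, and $\Ad(a^\tau)=e^{\tau\partial}$. Implied constants below depend only on $Y$ and $n$.

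\begin{prop}\label{approx}
For every sufficiently large integer $N$ there are $R\ge N$, $x\in Y$, a subalgebra $\mathcal E\ni I$ of $M_n(\R)$ with a basis $\theta_1,\dots,\theta_m\in\End(x)$, and a subset $\Sigma$ of the unit ball of $P$ such that:
\begin{enumerate}
\item[(i)] $\|\theta_l\|\le R$ and $\|[\theta_l,\pi_k]\|\le R^{-N}$ for all $l$ and all $k\ge3$;
\item[(ii)] $\omega=\theta_1\wedge\dots\wedge\theta_m$ satisfies $\|\partial\omega\|\le R^{-N}\|\omega\|$;
\item[(iii)] $\Sigma$ is $R^{-N}$-separated, $|\Sigma|\ge R^{dN-2}$, and $\dist(p,\mathcal E)=O(R^{-N})$ for all $p\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $M=10n^2$, $\varepsilon=1/N$ and $D=N^{2M}$. Choose an integer $L\ge N$ such that Proposition \ref{rec} applies to all $T\ge L$. Put $R_j=\exp(LN^{2j})$ for $0\le j\le M$, and define
$$\|\theta\|_*=\|\theta\|+R_M\sum_{k\ge3}\|[\theta,\pi_k]\|.$$
This norm is submultiplicative, and $\|\Ad(a^{\tau})\theta\|_*\le e^{|\tau|}\|\theta\|_*$. Let $\mathcal E_y(\lambda)$ be the real span of $\{\theta\in\End(y):\|\theta\|_*\le\lambda\}$.

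For each $y$, the space $\mathcal E_y(R_j)$ differs from $\mathcal E_y(R_{j+1})$ for at most $n^2$ values of $j$. So for some $j<M$ the set
$$\Omega=\{y\in Y:\mathcal E_y(R_j)=\mathcal E_y(R_{j+1})\}$$
has measure at least $0.9$. Put $R=R_j$, so that $R_{j+1}=R^{N^2}$. Define $T$ and $\tau$ by $e^T=R^N$ and $e^\tau=R^{N^2-1}$. Then $T\ge L$ is an integer and $e^{DT}\ge R_M$. Choose $x$ and $\Sigma$ as in Proposition \ref{rec} such that $x$, $a^\tau x$ and $a^{-\tau}x$ all lie in $\Omega$.

Let $\mathcal E=\mathcal E_x(R)$, with a basis of elements $\theta_l\in\End(x)$ satisfying $\|\theta_l\|_*\le R$. Then (i) holds. Since $\|\theta_l\theta_{l'}\|_*\le R^2$ and $x\in\Omega$, the space $\mathcal E$ is an algebra, and it contains $I$.

For $y=a^{\pm\tau}x$ we have $\Ad(a^{\pm\tau})\mathcal E\subset\mathcal E_y(R^{N^2})=\mathcal E_y(R)$. The reverse inclusion holds by symmetry. Let $\omega_0$ be the wedge of a $\Z$-basis of $\mathcal E\cap\End(x)$. Hadamard's inequality in $\mathcal E_y(R)$ gives $\|e^{\pm\tau\partial}\omega_0\|\le R^{n^2}$. So the components of $\omega_0$ for the non-zero eigenvalues of $\partial$ have norm at most $R^{n^2}e^{-\tau}$. As $\|\omega_0\|$ is bounded below, we obtain for large $N$
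$$\|\partial\omega_0\|\le\delta\|\omega_0\|,\qquad\text{where }\delta=R^{-N^2/2}.$$
This proves (ii). Expanding $\partial\omega_0$ in an orthonormal basis of $M_n(\R)$ adapted to $\mathcal E$, we also get
\begin{equation}\label{near}
\dist(\partial\theta,\mathcal E)\le\delta\|\theta\|\qquad(\theta\in\mathcal E).
\end{equation}

Let $p\in\Sigma$, and let $\gamma$ and $b$ be as in \eqref{gamma}. Then $\|\gamma\|_*=O(R^N)$, so $\gamma\in\mathcal E$. Write $b=\left(\begin{smallmatrix}b_1&b_2\\b_3&b_4\end{smallmatrix}\right)$ with respect to $V_1\oplus(V_2\oplus\dots\oplus V_r)$. Then
$$\gamma=\begin{pmatrix}b_1-e^Tpb_3&\ e^{-T}b_2-pb_4\\ e^Tb_3&b_4\end{pmatrix}.$$
The upper right part $\gamma_+=\frac12(\partial^2+\partial)\gamma$ and the block diagonal part $\gamma_0=\gamma-\partial^2\gamma$ lie within $O(\delta R^N)$ of $\mathcal E$, by \eqref{near}. By the Cayley--Hamilton theorem, $b_4^{-1}=\psi(b_4)$ for a polynomial $\psi$ of degree less than $n$ with bounded coefficients. Since $\mathcal E$ is an algebra, the matrix
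$$\gamma_+\psi(\gamma_0)=(e^{-T}b_2-pb_4)b_4^{-1}=-p+O(R^{-N})$$
lies within $O(\delta R^{nN})$ of $\mathcal E$. For large $N$ this gives (iii).
\end{proof}

\subsection{Passage to the limit}
We make these approximations exact by working in Robinson's field of asymptotic numbers \cite{LR}. Index the data of Proposition \ref{approx} by $N$, and fix a non-principal ultrafilter on the set of indices. Statements about sequences are understood to hold for a set of $N$ in the ultrafilter. In particular, $m$ is constant.

Call a real sequence $(z_N)$ \emph{moderate} if $|z_N|\le R_N^{\lambda}$ for some fixed $\lambda$. Call it \emph{negligible} if $|z_N|\le R_N^{-\lambda}$ for every fixed $\lambda$. The moderate sequences modulo the negligible ones form a field $\K\supset\R$. A sequence of non-zero integers is never negligible. The quotients of moderate integer sequences form a subfield $\kk\subset\K$.

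Write $x_N=g_N\Z^n$ with $g_N$ bounded in $G$. The class $g$ of $(g_N)$ defines a $\kk$-structure $\mathcal V=g\kk^n$ on $\K^n$. Let $E\subset\End_\kk(\mathcal V)$ be the $\kk$-span of the classes of $\theta_1,\dots,\theta_m$. A subscript $\K$ denotes the $\K$-span. Call a $\kk$-subspace $W\subset\mathcal V$ \emph{special} if $\pi_kW_\K\subset W_\K$ for all $k\ge3$.

\begin{prop}\label{limit}
The following hold.
\begin{enumerate}
\item[(1)] $E$ is a unital $\kk$-algebra which commutes with $\pi_3,\dots,\pi_r$.
\item[(2)] If $W$ is special, then $\dim_\K\pi_kW_\K=\frac{n_k}{n}\dim_\kk W$ for $k\ge3$.
\item[(3)] $E_\K$ is stable under $\partial$. Its eigenspaces $E_+\subset(\fu_{12})_\K$ and $E_-\subset(\fu_{21})_\K$, for the eigenvalues $1$ and $-1$, have the same dimension.
\item[(4)] $\dim_\K(E_+\cap P_\K)\ge d$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The norms $\|\omega_N\|$ are bounded below, so the classes of the $\theta_l$ are linearly independent over $\K$. By Cramer's rule, the coordinates of $I$ and of $\theta_l\theta_{l'}$ in this basis are quotients of moderate integers. The commutation follows from (i).

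(2) Clearing denominators, represent a basis of $W$ by moderate sequences of vectors of $x_N$. Their wedge $w_N$ is a non-zero vector of an exterior power of $x_N$. Up to a negligible error, it is an eigenvector of $a_k^\tau$ with eigenvalue $e^{\lambda\tau}$, where $\lambda=\dim\pi_kW_\K-\frac{n_k}{n}\dim W$. Suppose that $\lambda\ne0$. Take $\tau_N=-\lambda'\,\mathrm{sgn}(\lambda)\log R_N$ with $\lambda'$ large and fixed. Then $a_k^{\tau_N}w_N\to0$ along the ultrafilter. This is impossible, because $a_k^{\tau_N}x_N\in Y$.

(3) By (ii), $\partial\omega=0$ over $\K$. Hence $\partial$ preserves $E_\K$ and has trace zero on it. Its eigenvalues lie in $\{0,\pm1\}$, and the two inclusions follow from (1).

(4) Consider the linear maps $p\mapsto p\wedge\omega_N$ on $P$. Their class has kernel $E_\K\cap P_\K=E_+\cap P_\K$; let $q$ be its dimension. If $q<\dim P$, some minor of size $\dim P-q$ is not negligible. So at least $\dim P-q$ singular values of the $N$-th map exceed $R_N^{-\lambda}$, for a fixed $\lambda$. By (iii), $\|p\wedge\omega_N\|=O(R_N^{n^2-N})$ for $p\in\Sigma_N$. Therefore $\Sigma_N$ lies within $R_N^{\lambda'-N}$ of a $q$-dimensional subspace, and
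$$R_N^{dN-2}\le|\Sigma_N|\le R_N^{qN+\lambda''}$$
with $\lambda',\lambda''$ fixed. Hence $q\ge d$.
\end{proof}

\subsection{The structure of $E$}
Let $\overline\K$ be an algebraic closure of $\K$. Note that $E_\K\cong E\otimes_\kk\K$. The kernel and the image of every element of $E$ are special.

\begin{prop}\label{coprime}
If the pair $(1,2)$ is not exceptional, then $d=0$.
\end{prop}

\begin{proof}
By Proposition \ref{limit}(2), $n$ divides $n_k\dim W$ for every special $W$ and every $k\ge3$. Since $\gcd(n,n_3,\dots,n_r)=1$, the only special subspaces are $0$ and $\mathcal V$. So $E$ is a division algebra. Let $q$ be its degree over its centre. Then $E\otimes\overline\K$ is a product of copies of $M_q(\overline\K)$, and it has modules of dimensions $n,n_3,\dots,n_r$. Hence $q=1$ and $E$ is a field. In characteristic zero, $E_\K$ then has no non-zero nilpotent elements. Thus $E_+=0$, and $d=0$ by Proposition \ref{limit}(4).
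\end{proof}

\begin{prop}\label{even}
Suppose that all blocks have dimension $2$. Then $d\le2$. If $d>1$, the images of the elements of $P$ span $V_1$.
\end{prop}

\begin{proof}
By Proposition \ref{limit}(4), it is enough to show that $\dim E_+\le2$, and that in case of equality the images of the elements of $E_+$ span $(V_1)_\K$. Indeed, if $d>1$ we then have $E_+\subset P_\K$.

By Proposition \ref{limit}(2), a special subspace $W\ne0,\mathcal V$ has dimension $r$. Each $\pi_kW_\K$, $k\ge3$, is a line, and so $(\pi_1+\pi_2)W_\K$ is a plane.

Suppose first that the radical $J$ of $E$ is non-zero. Then $W=J\mathcal V$ is special of dimension $r$. The special subspace $JW$ is smaller, so $JW=0$. Let $F$ be the algebra of $\kk$-endomorphisms of $W$ whose extensions to $W_\K$ commute with $\pi_3,\dots,\pi_r$. Its elements have special kernels, so $F$ is a division algebra. It acts on the line $\pi_3W_\K$, so it is a field. The same argument gives a field $F'$ for $\mathcal V/W$.

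The homomorphism $E\to F\times F'$ has kernel $J$, and $(F\times F')\otimes\K$ has no non-zero nilpotent elements. Hence $E_\pm\subset J_\K$. Any non-zero $\theta_0\in J$ induces an isomorphism $\mathcal V/W\to W$, and therefore $J\subset F\theta_0$. So an element of $E_+\oplus E_-$ has the form $z\theta_0$, where $z\in F\otimes\K$ vanishes on $\pi_kW_\K$ for all $k\ge3$. Such a $z$ is determined by its restriction to the plane $(\pi_1+\pi_2)W_\K$. A commutative subalgebra of $M_2(\K)$ has dimension at most $2$. By Proposition \ref{limit}(3), we get $\dim E_+\le1$.

Suppose now that $E$ is semisimple. Let $E'$ be a simple factor of $E$. The subspace $E'\mathcal V$ is special and non-zero, so $\pi_3(E'\mathcal V)_\K$ is an $E'_\K$-module of dimension $1$ or $2$. The simple factors of $E'\otimes\overline\K$ all have the same size. Hence every simple factor $B$ of $E\otimes\overline\K$ is $\overline\K$ or $M_2(\overline\K)$.

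The derivation $\partial$ preserves each $B$ and is inner on it. So each $B$ contributes at most one dimension to $E_+\otimes\overline\K$. A factor which contributes contains a non-zero element vanishing on $V_3,\dots,V_r$. Being simple, the whole factor vanishes on them. Its image $B\overline\K^n$ is then a subspace of $(V_1\oplus V_2)\otimes\overline\K$ of dimension at least $2$. The images of distinct factors are independent. So at most two factors contribute. If two do, the images of their elements of $E_+\otimes\overline\K$ are independent non-zero subspaces of the plane $V_1\otimes\overline\K$, and they span it.
\end{proof}

\subsection{Proof of Theorem \ref{entropy}}
If $\mu$ is invariant under a non-trivial one-parameter subgroup of some $U_{ij}$, the theorem follows from Proposition \ref{unip}. Otherwise Propositions \ref{coprime} and \ref{even} apply to every ordered pair of indices.

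Part (a) follows from Proposition \ref{coprime}, (L2) and the bound $d_{ij}\le n_in_j$.

For part (b), fix $i$. If $d_{ij}\le1$ for all $j$, then $h_\mu(a_i)\le r-1$ by (L2). Suppose that $d_{ij}>1$ for some $j$. For $k\ne i,j$ we have $P_{ki}P_{ij}=0$ by (L3). The images of the elements of $P_{ij}$ span $V_i$, so $P_{ki}=0$ and $d_{ki}=0$. By (L2) and Proposition \ref{even},
$$h_\mu(a_i)=d_{ji}\le2\le r-1.\qed$$

\section{Proof of Theorem \ref{main}}

We use the blocks of subsection \ref{forms}.

\subsection{The upper bound}
The lattices with bounded $A$-orbit are the union of the compact $A$-invariant sets
$$Y_q=\{x\in X: |f_0(v)|\ge1/q\text{ for all }v\in x\setminus\{0\}\},\qquad q=1,2,\dots$$
Fix $Y=Y_q$ and put $h_i=h_{\rm top}(a_i|Y)$. We bound $h_i$ by (T2) and Theorem \ref{entropy}.

If $t=0$, then $h_i\le s-1$ for each of the $s$ blocks.

If $t\ge1$, an exceptional pair must contain every block of dimension $1$, and $n$ must be even. So there is no exceptional pair unless $t=2$, and in that case the only one consists of the two blocks of dimension $1$. For $t=2$ we get $h_i\le1$ for these two blocks and $h_i=0$ for the others. For $t\notin\{0,2\}$ all $h_i$ vanish.

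In every case,
\begin{equation}\label{sum}
h_1+\dots+h_r\le\kappa(s,t).
\end{equation}

Let $\rho$ be small and let $\varepsilon>0$. By the definition of topological entropy and (T1), for large $T$ the set $Y$ is covered by at most $e^{(h_i+\varepsilon)T}$ sets with the following property. If $x$ and $bx$ lie in one of them and $b\in B_\rho$, then $a_i^Tba_i^{-T}\in B_\rho$. In that case $\|\pi_ib\pi_j\|\le e^{-T}$ for all $j\ne i$.

Intersect these $r$ covers. By \eqref{sum}, we obtain at most $e^{(\kappa(s,t)+r\varepsilon)T}$ sets. In each of them, every displacement $b\in B_\rho$ lies within $O(e^{-T})$ of $C$. Let $O\subset G$ be a ball so small that $OO^{-1}\subset B_\rho$. Then the image of $\{g\in O:g\Z^n\in Y\}$ in $C\backslash G$ is covered by that many sets of diameter $O(e^{-T})$. So its upper box dimension is at most $\kappa(s,t)$. The admissible zero loci are covered by the images of countably many such sets. Hence their packing dimension is at most $\kappa(s,t)$.

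\subsection{The lower bound}
If $t\notin\{0,2\}$, we only need one admissible form. The norm form of a number field of signature $(s,t)$ will do; such fields exist by \cite[Proposition 2.5]{T2}.

Let $t=0$, and consider the form \eqref{fam0} at $(y,z)\in\Z^s\times\Z^s$. If $y\ne0$, its value is at least $\prod_i\lambda_i(y)^2\ge1$. If $y=0$ and $z\ne0$, its value is $\prod_i\lambda_i(z)^2\ge1$. So it is admissible. Its zero locus is the union of the subspaces
$$\Big\{\lambda_i(y)=0,\ \ \lambda_i(z)+\sum_{j\ne i}m_{ij}\lambda_j(y)=0\Big\},\qquad 1\le i\le s.$$
As the $m_{ij}$ vary, these loci fill a submanifold of dimension $s(s-1)$.

Let $t=2$, and let $F$ be totally real of degree $s+1$. The embeddings of $F$ realize $\mathcal O_F^2$, after rescaling, as a unimodular lattice $x_F\subset(\R^2)^{s+1}$. Take the two axes of the first plane and the other $s$ planes as blocks. Put $G_F=\mathrm{SL}_2(\R)^{s+1}$.

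The group $A$ is the product of two subgroups. One is the positive diagonal subgroup $A_0$ of the first factor of $G_F$. The other is the group $A'$ of those elements which are scalar on each of the $s+1$ planes. The group $A'$ commutes with $G_F$, and by Dirichlet's unit theorem $A'x_F$ is compact. So, for $h\in G_F$, the orbit $Ahx_F$ is bounded whenever the $A_0$-orbit of $h$ in $G_F/\mathrm{SL}_2(\mathcal O_F)$ is bounded.

Kleinbock and Margulis \cite{KM} proved that the bounded orbits of a non-quasiunipotent one-parameter subgroup have full Hausdorff dimension in the quotient of a semisimple group without compact factors by an irreducible lattice. So the set of such $h$ has full dimension in $G_F$. The zero locus of the form attached to $h$ depends only on the two lines which the first component of $h$ maps to the axes. These loci form a surface in $\mathcal Z_{s,2}$, onto which $G_F$ maps by a submersion. On a dense open part of it they are the zero loci of the forms \eqref{fam2}. Hence the admissible ones have Hausdorff dimension $2$.

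\subsection{Conclusion}
Hausdorff dimension never exceeds packing dimension, so both equal $\kappa(s,t)$ for the admissible zero loci. Taking the full preimage under a surjective submersion raises both dimensions by the dimension of the fibres. The map $\mathcal F_{s,t}\to\mathcal Z_{s,t}$ gives the second assertion of Theorem \ref{main}. The map $G\to\mathcal Z_{s,t}$ gives Corollary \ref{cor}, since $H$ contains a conjugate of $A$ as a cocompact subgroup. \qed

\section{Proof of Theorem \ref{little}}

Take three blocks of dimensions $1,k,l$, so that $n=1+k+l$. The hypothesis on $k$ and $l$ says that there is no exceptional pair. Let $A^+$ consist of the elements of $A$ whose eigenvalues on $V_2$ and $V_3$ are at least $1$. It contains $a_1^{-1}$. Put
$$x_{\xi,\eta}=\{(q,\,q\xi-p,\,q\eta-p'):q\in\Z,\ p\in\Z^k,\ p'\in\Z^l\}\in X.$$

Suppose that the lower limit in the theorem is positive. Then no term $q\langle q\xi\rangle^k\langle q\eta\rangle^l$ vanishes, since otherwise the terms for all multiples of $q$ would vanish too. So all terms are at least some $\delta\in(0,1)$. For a vector $v\in x_{\xi,\eta}$ with $q\ne0$, the $A$-invariant product $\prod_i\|\pi_iv\|^{n_i}$ is at least $\delta$. A non-zero vector with $q=0$ has norm at least $1$ and is not shortened by $A^+$. Hence $x_{\xi,\eta}$ belongs to
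$$Y_\delta=\{x\in X:\|av\|\ge\delta^{1/n}\text{ for all }a\in A^+,\ v\in x\setminus\{0\}\}.$$
This set is compact, and $A^+Y_\delta\subset Y_\delta$. By Theorem \ref{entropy}(a) and (T2), $h_{\rm top}(a_1^{-1}|Y_\delta)=0$.

Restrict $(\xi,\eta)$ to a small cube. The lattices $x_{\xi,\eta}$ and $x_{\xi',\eta'}$ differ by the unipotent matrix whose first column is $(1,\xi'-\xi,\eta'-\eta)$ and whose other columns are those of $I$. Conjugation by $a_1^{-T}$ multiplies its off-diagonal part by $e^T$. By (T1), the parameters in the cube with $x_{\xi,\eta}\in Y_\delta$ are covered by $e^{o(T)}$ sets of diameter at most $e^{-T}$. They therefore have upper box dimension zero. The exceptional set is contained in a countable union of such sets. \qed

\end{document}
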